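\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\om}{\omega}
\newcommand{\vp}{\varphi}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Global existence of scalar-flat K\"ahler ALE metrics]{Global existence theory for scalar-flat \\ K\"ahler ALE surfaces}
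\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which ALE K\"ahler surfaces carry a scalar-flat K\"ahler ALE metric in every K\"ahler class. This happens if and only if the negative part of the Zariski decomposition of $-K_X$ has no coefficient greater than one. In particular, such metrics exist in every K\"ahler class on every minimal ALE K\"ahler surface, as conjectured by Han and Viaclovsky. The statement fails for some non-minimal surfaces, including an eleven-fold blow-up of $\CC^2$.
\end{abstract}
\maketitle

\section{Introduction}

We study the existence of scalar-flat metrics on the following spaces.

\begin{definition}
A complete K\"ahler surface $(X,g,J)$ is \emph{ALE of order $\mu$} if the complement of a compact set can be identified with $(\RR^4\setminus \overline B)/\Gamma$ in such a way that
\[
\partial^{\mathcal I}(g-g_{Euc})=O(r^{-\mu-|\mathcal I|})
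\]
for all multi-indices $\mathcal I$. Here $B$ is a ball and $\Gamma\subset {\rm U}(2)$ is a finite group acting freely on $S^3$. The surface is \emph{minimal} if it contains no $(-1)$-curve.
\end{definition}

\begin{remark}
We always assume that $\mu>1$, and then lower $\mu$ so that $1<\mu<2$. No scalar-flat metric is excluded, since these have order at least $2$ in suitable coordinates \cite{LM}.
\end{remark}

Scalar-flat K\"ahler ALE metrics on minimal resolutions of $\CC^2/\Gamma$ were found by LeBrun \cite{LeB}, Kronheimer \cite{Kr}, Calderbank-Singer \cite{CS} and Lock-Viaclovsky \cite{LV}. Honda \cite{Ho} deformed LeBrun's metrics. Han and Viaclovsky \cite[Theorem 1.4]{HV19} then showed that any scalar-flat K\"ahler ALE metric persists under all \emph{small} deformations of the complex structure and the K\"ahler class.

In \cite{HV20} they turned to large deformations of minimal surfaces. They obtained metrics in some K\"ahler class for every complex structure in the Artin component, and in all components when $\Gamma$ is cyclic. They reached every K\"ahler class under a volume noncollapsing hypothesis. They verified this hypothesis for the groups $\frac13(1,1)$, $\frac15(1,2)$, $\frac17(1,3)$ and for five infinite families of non-Artin components, and they conjectured that existence holds for every group, every complex structure in the versal family and every K\"ahler class. Recently Yao \cite{Yao} proved that a K\"ahler class contains at most one scalar-flat ALE metric with given asymptotics.

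We prove this conjecture, and we also decide what happens without minimality. The answer is given by one number. An ALE K\"ahler surface contains finitely many compact irreducible curves $E_i$. They are smooth and rational, and their intersection matrix is negative definite (see Section \ref{ale}). We write $E=\bigcup E_i$. The K\"ahler cone is
\[
\KK(X)=\{\kappa\in H^2(X,\RR) : \kappa\cdot E_i>0 \text{ for all } i\}.
\]

\begin{definition}
Let $N=\sum n_iE_i$ be the negative part of the Zariski decomposition of $-K_X$. That is, $N$ is the unique effective $\QQ$-divisor supported on $E$ such that $(K_X+N)\cdot E_i\le 0$ for all $i$, with equality whenever $n_i>0$. Define
\[
n(X)=\max_i n_i ,
\]
with $n(X)=0$ if $E$ is empty.
\end{definition}

This number depends only on the intersection matrix of the $E_i$. The inequality $n(X)\le1$ says that the pair $(X,N)$ is log canonical. The main theorem is the following.

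\begin{theorem}\label{main}
Let $(X,J,\om)$ be an ALE K\"ahler surface of order $\mu\in(1,2)$.
\begin{itemize}
\item[(a)] If $n(X)\le 1$, then there is a function $u\in C^\infty_{2-\mu}(X)$ such that $\om+\ddc u$ is a scalar-flat K\"ahler ALE metric.
\item[(b)] If $n(X)>1$, then there is a nonempty open set of classes in $\KK(X)$ which contain no scalar-flat K\"ahler ALE metric.
\end{itemize}
Thus $X$ carries a scalar-flat K\"ahler ALE metric in every K\"ahler class if and only if $n(X)\le1$.
\end{theorem}

\begin{remark}
Part (a) needs no initial scalar-flat metric and no smallness of any kind. When $n(X)>1$ we give a numerical necessary condition on the class (Proposition \ref{obstr}), but we do not determine exactly which classes contain scalar-flat metrics.
\end{remark}

\subsection{Minimal surfaces and blow-ups}
Minimal surfaces have $n(X)<1$, which gives the conjecture of \cite{HV20}.

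\begin{theorem}\label{minimal}
Let $X$ be a minimal ALE K\"ahler surface, or the blow-up of one at finitely many distinct points not lying on compact curves. Fix ALE coordinates. Then each class in $\KK(X)$ contains exactly one scalar-flat K\"ahler metric which is ALE of order greater than $1$ in these coordinates.
\end{theorem}

The uniqueness assertion is Yao's theorem. Theorem \ref{minimal} applies to all groups $\Gamma$, and to the minimal resolution of every fiber over every component of the versal deformation of $\CC^2/\Gamma$. It also applies to the blow-up of $\CC^2$ at arbitrary distinct points, with arbitrary areas.

Both alternatives in Theorem \ref{main} occur among iterated blow-ups of $\CC^2$. Blow up the origin to get a curve $E_0$. Blow up $k\geq 2$ points of $E_0$ to get curves $E_1,\dots,E_k$. Finally blow up one point of each $E_j\setminus E_0$ to get curves $E_1',\dots,E_k'$. Call the result $X_k$.

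\begin{corollary}\label{example}
The surface $X_k$ carries a scalar-flat K\"ahler ALE metric in every K\"ahler class if and only if $k\le4$. On $X_5$ there is none in the class $\kappa$ if
\[
2\,\kappa\cdot(E_0+E_1+\dots+E_5)<\min_j \kappa\cdot E_j'.
\]
\end{corollary}

Here is an outline. Sections \ref{not} and \ref{ale} contain preliminaries. In Section \ref{conv} we transfer the convexity theorem of Berman-Berndtsson \cite{BB} to compactly supported potentials; this reduction also underlies \cite{Yao}. In Section \ref{pot} we prove scale-invariant estimates for potentials. These use Ko{\l}odziej's iteration \cite{Ko} and auxiliary Monge-Amp\`ere equations in the manner of Chen-Cheng \cite{CC} and Guo-Phong-Tong \cite{GPT}. Section \ref{path} sets up a continuity path, which is a variant of Chen's path \cite{Ch18}; for related equations on compact manifolds see Sha \cite{Sha}.

The main difficulty is that the region where a solution is far from Euclidean might expand without bound. This is excluded in Section \ref{scale}. A maximum principle based on the divisor $N$ bounds the depth of the potential. Convexity, applied at a metric with a bump of positive scalar curvature, then forces the entropy to be small compared with the volume of that region. For $n(X)<1$, our hypothesis is a local form of the Fano type condition used by Boucksom-Jonsson-Trusiani \cite{BJT} on compact varieties. The case $n(X)=1$ needs a further argument, which uses the positive area of $N$.

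Section \ref{exist} completes the proof of part (a) by localizing the higher order estimates of \cite{CC}. Section \ref{non} proves part (b). It is modeled on the slope instability of Ross-Thomas \cite{RT} and on Odaka's theorem \cite{Od} that singularities worse than log canonical are destabilizing. Section \ref{app} contains the applications.

\section{Notation}\label{not}

We use $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and
\[
\Ric(\om)=-\ddc\log\om^2,\quad S(\om)=\tr_\om\Ric(\om),\quad \Delta_\om=\tr_\om\ddc,\quad |\nabla f|^2_\om=\tr_\om(df\wedge d^cf).
\]
Given an ALE K\"ahler form $\om_0$, put $\om_\vp=\om_0+\ddc\vp$, $\theta=\Ric(\om_0)$, $S_0=S(\om_0)$ and $dV=\om_0^2$. The subscripts $0$ and $\vp$ refer to $\om_0$ and $\om_\vp$. Distances, balls, norms and integrals of functions are taken with respect to $\om_0$ unless indicated otherwise. The mean of $f$ over a ball $B$ is $f_B$.

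We extend the radius to a smooth function $r\ge1$ and fix a point $o\in X$. A tensor $f$ lies in $C^\infty_\delta$ if $\nabla^kf=O(r^{\delta-k})$ for all $k$. We have $J-J_{Euc}\in C^\infty_{-\mu}$ on the end \cite{HL}. The smooth cutoff $\eta:\RR\to[0,1]$ equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. The notation $A\lesssim B$ means $A\le CB$ with $C$ depending only on $(X,\om_0)$.

Let $\EE$ be the completion of $C_c^\infty(X)$ in the norm $\|\nabla\vp\|_{H^{10}}$, and let $\HH=\{\vp\in\EE:\om_\vp>0\}$. By the Sobolev and Hardy inequalities, an element $\vp\in\EE$ tends to zero at infinity along with its first eight derivatives, $\|\vp/r\|_{L^2}\lesssim\|\nabla\vp\|_{L^2}$, and $\eta(r/j)\vp\to\vp$ in $\EE$. For $\vp\in\HH$ we write
\[
F=\log(\om_\vp^2/\om_0^2),\qquad \Ent(\vp)=\int (Fe^F-e^F+1)\,dV .
\]
The integrand is nonnegative, and it is $\gtrsim(1+F)e^F$ where $F\ge\frac14$. Hence for every measurable set $A$,
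\begin{equation}\label{mass}
\int_A(1+F_+)\,\om_\vp^2\lesssim |A|+\Ent(\vp).
\end{equation}

We use the following standard facts about ALE surfaces.

First, for a small fixed $\delta_0$, the ball $B(x,\delta_0r(x))$ lies in a holomorphic chart in which $r(x)^{-2}\om_0$ has uniformly bounded geometry. There are smooth functions $b_x$ with
\[
d(x,\cdot)^2\lesssim b_x\lesssim d(x,\cdot)^2,\qquad -\tfrac14\om_0\le\ddc b_x\le\tfrac14\om_0 .
\]
To get $b_x$, interpolate between $d(x,\cdot)^2$ and $r^2+r(x)^2$ within the above ball, and multiply by a small constant.

Second, $|B(x,t)|$ is comparable to $t^4$ and the scale-invariant Poincar\'e inequality holds. So the mean value, Harnack and John-Nirenberg inequalities hold uniformly at all scales \cite{SC}. The Green function is $O(d^{-2})$, and it satisfies a scale-invariant H\"older estimate with some exponent $\gamma\in(0,1)$. Green's formula therefore gives, for $f\in\EE$ and $B=B(x,t)$,
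\begin{equation}\label{osc}
\frac1{|B|}\int_B|f-f_B|\lesssim\sum_{j\ge0}2^{-\gamma j}\ell_f(x,2^jt),\qquad \ell_f(x,t):=t^{-2}\int_{B(x,t)}|\Delta_0f| .
\end{equation}

Third, if $f\in C_c^\infty(X)$ and $f\geq0$, then
\begin{equation}\label{CY}
\om_w^2=(1+f)\,\om_0^2
\end{equation}
has a solution $w\in C^\infty_{-3/2}\cap\HH$ by \cite[Theorem 2.1]{CH}.

\section{ALE K\"ahler surfaces}\label{ale}

The following statement collects results of \cite{LM,HL,HRS} and \cite{EV}.

\begin{proposition}\label{structure}
An ALE K\"ahler surface $X$ is a resolution of a Stein surface $Y$ with quotient singularities, with exceptional set $E$. Also, $X=\hat X\setminus D_\infty$, where $\hat X$ is a smooth projective surface with $h^{2,0}(\hat X)=0$, and $D_\infty$ is the support of an effective divisor having positive degree on each component of $D_\infty$.
\end{proposition}

Indeed, $Y$ is a deformation of $\CC^2/\Gamma$ by \cite[Theorem A]{HRS}, and quotient surface singularities deform to quotient singularities \cite{EV}. The surface $\hat X$ resolves the orbifold compactification in \cite[Section 2]{HRS}, whose curve at infinity has positive self-intersection. The divisor is a multiple of the pull-back of that curve minus a small exceptional divisor.

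Quotient singularities are rational and log terminal. So $E$ is a simple normal crossing divisor of smooth rational curves, and $H^1(X,\oo)=0$. A line bundle with nonnegative degree on every $E_i$ is generated by its sections near $E$ \cite[Theorem 12.1]{Li}. The $\QQ$-divisor $N_Y=\sum y_iE_i$ defined by $(K_X+N_Y)\cdot E_i=0$ has all $y_i<1$.

Fix $U=\{r\le r_0\}$ containing $E$ in its interior. Choose metrics on $\oo(E_i)$ for which the defining sections $s_i$ satisfy $|s_i|\le1$, with equality outside $U$. Write $\ddc\log|s_i|^2=[E_i]-\Theta_i$.

\begin{lemma}\label{pos}
There is a smooth plurisubharmonic function $\xi$, equal to $\log r^2+r^{-1}$ near infinity, with the following properties. Let $\alpha$ be a closed real $(1,1)$-form.
\begin{itemize}
\item[(i)] If $\alpha=O(r^{-3})$ and $\alpha\cdot E_i>0$ for all $i$, then $\alpha+\ddc(f+B\xi)\gtrsim r^{-3}\om_0$ for some $f\in C_c^\infty$ and $B>0$.
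\item[(ii)] If $\alpha=O(r^{-3})$ is a curvature form of a $\QQ$-line bundle and $\alpha\cdot E_i\ge0$ for all $i$, then $\alpha+\ddc(f+B\xi)\ge0$ for some such $f$ and $B$.
\item[(iii)] If $\alpha\gtrsim\om_0$ near infinity and $\alpha\cdot E_i>0$ for all $i$, then $\alpha+\ddc f>0$ for some $f\in C_c^\infty$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $\mu>1$, we have $\ddc(\log r^2+r^{-1})\gtrsim r^{-3}\om_0$ near infinity. Take the regularized maximum of this function with a large constant, and add a small multiple of a cut-off strictly plurisubharmonic function pulled back from $Y$. This gives $\xi$, strictly plurisubharmonic on $X\setminus E$.

A class with positive degree on each component of a compact curve has a representative which is positive near the curve. In case (ii), generation by sections gives a representative which is semipositive near $E$. Adding $B\ddc\xi$ with $B$ large proves (i) and (ii). For (iii), use $B\eta(r/T)\xi$ in place of $B\xi$ with $T$ large. The cutoff contributes only $O(T^{-2}\log T)$.
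\end{proof}

Every class in $H^2(X,\RR)$ is represented by a harmonic $(1,1)$-form in $C^\infty_{-3}$ \cite[Section 2.2]{HV20}. So by (iii), every class in $\KK(X)$ contains an ALE K\"ahler metric of order $\mu$ in the given coordinates.

Applying (ii) to $-K_X-N$ and $-K_X-N_Y$, we obtain functions $\psi$ and $\psi_Y$ with
\begin{equation}\label{psi}
\theta+\ddc\psi\ge[N],\qquad \theta+\ddc\psi_Y\ge[N_Y].
\end{equation}
They differ from $\sum n_i\log|s_i|^2$ and $\sum y_i\log|s_i|^2$ by functions of the form $f+B\xi$. Choose $a_i>0$ such that $\sum a_iE_i$ has negative degree on each $E_j$. Then (i) gives a plurisubharmonic function $\xi_+=\sum a_i\log|s_i|^2+f+B\xi$.

\begin{lemma}\label{ref}
After adding $\ddc u$ with $u\in C^\infty_{2-\mu}$, we may assume that
\[
S_0\in C^\infty_{-2-2\mu},\qquad \int S_0\,dV=0 .
\]
\end{lemma}

\begin{proof}
For $u\in C^\infty_{2-\mu}$ we have $S(\om_u)=S_0-\Delta_{Euc}^2u$ modulo $C^\infty_{-2-2\mu}$ on the end. As $2-\mu$ is not an integer, we can solve $\Delta^2_{Euc}u=S_0$ there. Cutting off $u$ far out preserves positivity and gives the first property.

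Now take $u=\lambda\log r$, again cut off far out. Since $\Delta^2_{Euc}\log r=0$, the first property persists. Moreover
\begin{equation}\label{div}
S(\om_u)\om_u^2-S_0\om_0^2=2\,d(\theta\wedge d^cu-d^cF\wedge\om_u),
\end{equation}
and $F$ is a nonzero constant times $\lambda r^{-2}$ modulo $C^\infty_{-2-\mu}$. By Stokes' theorem the total scalar curvature changes by a nonzero constant times $\lambda$, so it can be made zero.
\end{proof}

From now on $\om_0$ has these two properties. We next prove a form of Lelong's monotonicity formula which is valid across the compact part of $X$.

\begin{lemma}\label{lelong}
If $\vp\in\HH$, $1\le t\le t'$ and $t'$ is larger than a fixed constant, then
\[
t^{-2}\int_{r\le t}\om_\vp\wedge\om_0\lesssim1+t'^{-2}\int_{t'\le r\le2t'}\om_\vp\wedge\om_0 .
\]
\end{lemma}

\begin{proof}
Uniformly in $t\geq1$, we have $\ddc\log(t^2+r^2)\ge C^{-1}t^2(t^2+r^2)^{-2}\om_0-Cr^{-3}\om_0$. By Lemma \ref{pos}(i) and scaling, there is a compactly supported closed form $\Theta$ with $\Theta+B\ddc\xi\ge Cr^{-3}\om_0$. The form
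\[
\Theta+\ddc\Big(\eta(r/t')\big(B\xi+\log(t^2+r^2)-(2B+2)\log t'\big)\Big)
\]
is closed with compact support, so its integral against $\om_\vp$ is the constant $[\Theta]\cdot[\om_0]$. It is nonnegative on $\{r\le t'\}$, it is $\gtrsim t^{-2}\om_0$ on $\{r\le t\}$, and it is $O(t'^{-2})$ on $\{t'\le r\le 2t'\}$.
\end{proof}

\begin{lemma}\label{embed}
For each compact $K\subset X$ there is a K\"ahler form on $\hat X$ equal to $\om_0$ on $K$.
\end{lemma}

\begin{proof}
Since $H^2(S^3/\Gamma,\RR)=0$, the class $[\om_0]$ has a compactly supported representative and so extends to $\hat X$. As $h^{2,0}(\hat X)=0$ and $H^1(X,\oo)=0$, we can write $\om_0=\alpha+\ddc u$ on $X$ with $\alpha$ a smooth closed $(1,1)$-form on $\hat X$.

The divisor of Proposition \ref{structure} has a metric with positive curvature near $D_\infty$. Let $s$ be its defining section. The regularized maximum of $-\log|s|^2$ and a large constant is the potential of a smooth form $\Theta\ge0$ on $\hat X$, zero on $K$ and positive near $D_\infty$. Let $\chi\in C_c^\infty(X)$ equal $1$ near the set where $\Theta$ is not positive. Then $\alpha+\ddc(\chi u)+B\Theta$ works for large $B$.
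\end{proof}

\section{Convexity of the K-energy}\label{conv}

The K-energy is the smooth functional on $\HH$ given by
\begin{equation}\label{M}
\MM(\vp)=\Ent(\vp)-\int\vp S_0\,dV+\int d\vp\wedge d^c\vp\wedge\theta .
\end{equation}
Its differential is $f\mapsto-\int fS(\om_\vp)\om_\vp^2$.

\begin{proposition}\label{convex}
Let $h,\vp\in\HH$ be smooth with compact support. There is a bounded, compactly supported function $v\le\vp-h$ such that
\begin{equation}\label{subgrad}
\MM(\vp)\ge\MM(h)-\int v\,S(\om_h)\,\om_h^2 .
\end{equation}
Suppose in addition that $w$ is a smooth function, nonpositive near infinity, with $h+w\le\vp$ and $|\nabla w|_0^2\le B$, and that $\om_{h+tw}\ge\frac12\om_0$ for $0\le t\le1$. Then $v$ can be chosen with $v\ge w-B$.
\end{proposition}

\begin{proof}
Let $A=\sup|h|+\sup|\vp|$. Take $T$ so large that $\{r\le T\}$ contains the supports of $h$ and $\vp$, that $w\le0$ outside this set, and that $-A\eta(r/T)\in\HH$. Extend $\om_0|_{\{r\le3T\}}$ to $\hat X$ by Lemma \ref{embed}. Let $u_t$, $0\le t\le1$, be the weak geodesic from $h$ to $\vp$ on $\hat X$ \cite{Ch00}. It is convex in $t$ and dominates every subgeodesic with smaller boundary values. Hence
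\[
-A\eta(r/T)\le u_t\le(1-t)h+t\vp .
\]
Thus $u_t$ vanishes outside $\{r\le2T\}$, and $v=\dot u_0$ satisfies $v\le\vp-h$.

Berman and Berndtsson \cite[Theorem 1.1 and Lemma 3.5]{BB} prove that the K-energy $\hat\MM$ of $\hat X$ is convex along $u_t$, and that
\[
\hat\MM(\vp)-\hat\MM(h)\ge-\int v\,(S(\om_h)-\bar S)\,\om_h^2 ,
\]
where $\bar S$ is the mean scalar curvature of $\hat X$. On our potentials, $\hat\MM-\MM$ is $\bar S$ times the Aubin-Yau energy. That energy is affine along $u_t$ with slope $\int v\,\om_h^2$. So the terms containing $\bar S$ cancel, and \eqref{subgrad} follows.

Finally, $\Phi_t=h+tw-Bt(1-t)$ satisfies $\ddot\Phi=2B\ge|\nabla\dot\Phi|^2_{\om_\Phi}$, so it is a subgeodesic. It is nonpositive for $r\ge2T$. Therefore $\max(\Phi_t,u_t)$ extends to a subgeodesic on $\hat X$ with the same boundary values as $u_t$. So $\Phi_t\le u_t$, with equality at $t=0$, and $v\ge w-B$.
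\end{proof}

\section{Estimates for K\"ahler potentials}\label{pot}

The scalar curvature plays no role in this section.

\begin{proposition}\label{bmo}
Let $\vp\in\HH$ and $\rho>0$, and suppose that $\int(e^{F/2}-1)^2\le\rho^4$. Then $\ell_\vp(x,t)\lesssim\rho^2$ for all $x$ and $t$, and $\|\vp\|_{BMO}\lesssim\rho^2$. The hypothesis holds if $\Ent(\vp)\le\rho^4$.
\end{proposition}

\begin{proof}
The last claim follows from $(\sqrt y-1)^2\le y\log y-y+1$. Let $\lambda_1,\lambda_2$ be the eigenvalues of $\om_\vp$ relative to $\om_0$. Put $q=(\sqrt{\lambda_1}-\sqrt{\lambda_2})^2$ and $g=e^{F/2}-1$. Then $(\ddc\vp)^2=(g^2-q)\,dV$, and this form has integral zero. Thus
\begin{equation}\label{qg}
\Delta_0\vp=q+2g,\qquad \int q=\int g^2\le\rho^4 .
\end{equation}
It follows that $\ell_\vp(x,t)\lesssim\rho^2$ for $t\ge\rho$.

For $t\le\rho$ we have $|\Delta_0\vp|\le\tr_0\om_\vp+2$, so it suffices to bound $t^{-2}\int_{B(x,t)}\om_\vp\wedge\om_0$. If $t\le\delta_0r(x)$, Lelong's monotonicity formula in a chart reduces this to the case $t=\min(\rho,\delta_0r(x))$. The case $t=\rho$ has been done. If $\delta_0r(x)\le t\le\rho$, then $\rho\gtrsim1$ and $B(x,t)\subset\{r\le Ct\}$, and we apply Lemma \ref{lelong} with $t'=C\rho$. The BMO bound now follows from \eqref{osc}.
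\end{proof}

Write $c_x=\vp_{B(x,\rho)}$. The BMO bound and the inequality $\Delta_0\vp\ge-2$ give
\begin{equation}\label{upper}
|c_x-c_y|\lesssim\rho^2\log(2+d(x,y)/\rho),\qquad \vp(x)\le c_x+C\rho^2 .
\end{equation}
Suppose that $\|f\|_{BMO}+|f_{B(x,\rho)}|\lesssim1$. Applying the John-Nirenberg inequality on the balls $B(x,2^j\rho)$ and summing, we find $\alpha>0$ such that for every $\beta>0$,
\begin{equation}\label{JN}
\int\exp(\alpha|f|-\beta b_x/\rho^2)\le C_\beta\,\rho^4 .
\end{equation}
Take $f=(\vp-c_x)/\rho^2$. For each fixed $C$ and a small $\beta$, we get
\begin{equation}\label{sub}
\int_{\{\vp-c_x+b_x\le C\rho^2\}}e^{\beta b_x/\rho^2}\lesssim\rho^4 .
\end{equation}

The next proposition bounds $\vp$ from below.

\begin{proposition}\label{depth}
Let $\vp\in\HH$ with $\Ent(\vp)\le\rho^4$. Fix $x\in X$, and put
\[
\Omega_x=\{\vp-c_x+b_x\le0\},\qquad m_x(k)=\int_{\Omega_x\cap\{F>k\}}\om_\vp^2 .
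\]
Then
\[
c_x-\vp(x)\lesssim\rho^2+\int_1^\infty\sqrt{m_x(k)}\,dk .
\]
\end{proposition}

\begin{proof}
Put $u=\vp-c_x+b_x$. For $\lambda\ge0$ let $M(\lambda)$ be the $\om_\vp^2$-measure of the compact set $\{u\le-\lambda\}$. By \eqref{sub} and \eqref{mass}, $M(0)\le M_0:=C\rho^4$.

Suppose that $M(\lambda)\le M$, where $0<M\le M_0$. Choose $0\le f\in C_c^\infty$ with $f\ge4e^F$ on $\{u\le-\lambda\}$ and $\int f\le5M$, and let $w$ solve \eqref{CY}. Apply \eqref{qg} to $w$. In this case $g\ge0$ and $g^2+2g=f$. So $\Delta_0w\ge0$ and $\int\Delta_0w=\int f$. By Green's formula and Proposition \ref{bmo},
\begin{equation}\label{wbmo}
w\le0,\qquad |w_{B(x,\rho)}|\lesssim M/\rho^2\lesssim\sqrt M,\qquad \|w\|_{BMO}\lesssim\sqrt M .
\end{equation}

We claim that $u+\lambda\ge w/2$. Otherwise $u+\lambda-w/2$ has a negative minimum. At that point $u<-\lambda$ and
\[
\om_\vp\ge\tfrac12\om_w+\tfrac12\om_0-\ddc b_x\ge\tfrac12\om_w .
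\]
This gives $e^F\ge(1+f)/4>e^F$, a contradiction.

Hence $w\le-2\delta$ on $\{u\le-\lambda-\delta\}$. Combine \eqref{JN} for $w/\sqrt M$ with \eqref{sub} by the Cauchy-Schwarz inequality. We get $|\{u\le-\lambda-\delta\}|\lesssim\rho^4e^{-\alpha\delta/\sqrt M}$. So for each $k\geq1$,
\[
M(\lambda+\delta)\le C\rho^4e^{k-\alpha\delta/\sqrt M}+m_x(k).
\]
Let $M_j=2^{-j}M_0$, let $k_j$ be the least $k\ge1$ with $m_x(k)\le M_j/4$, and put $\delta_j=C\sqrt{M_j}\,(k_j+j)$ with $C$ large. Then $M(\lambda)\le M_j$ implies $M(\lambda+\delta_j)\le M_{j+1}$. Thus $u\ge-\sum\delta_j$ everywhere. Finally,
\[
\sum_j\sqrt{M_j}\,(k_j-1)=\int_1^\infty\sum_{j:\,M_j<4m_x(k)}\sqrt{M_j}\;dk\lesssim\int_1^\infty\sqrt{m_x(k)}\,dk ,
\]
and $\sum\sqrt{M_j}\,(1+j)\lesssim\rho^2$.
\end{proof}

\begin{lemma}\label{aux}
Let $\vp\in\HH$ be smooth with $\Ent(\vp)\le\rho^4$. Let $\chi\in C_c^\infty$ satisfy $0\le\chi\le1$ and $\int\chi\,\om_\vp^2\lesssim\rho^4$, and let $w$ solve $\om_w^2=\om_0^2+9\chi\,\om_\vp^2$. Then
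\begin{equation}\label{auxsup}
0\le-w\lesssim\rho^2+\int_1^\infty\Big(\int_{F>k}\chi\,\om_\vp^2\Big)^{1/2}dk .
\end{equation}
Moreover, for $b=0$ or $b=b_x$,
\begin{equation}\label{auxlap}
\Delta_\vp(w/2-\vp-b)\ge3\sqrt\chi-2+\tfrac14\tr_\vp\om_0 .
\end{equation}
\end{lemma}

\begin{proof}
With $f=9\chi e^F$, we have $\Ent(w)\le\int f\log(1+f)\lesssim\rho^4$. As in \eqref{wbmo}, $w\le0$ and its means over balls of radius $C\rho$ are $O(\rho^2)$. For $k\ge1$, the inequality $1+f>e^k$ implies $f>1$ and $F>k-3$. So \eqref{auxsup} follows from Proposition \ref{depth}.

The left side of \eqref{auxlap} equals $\frac12\tr_\vp\om_w-2+\tr_\vp(\frac12\om_0-\ddc b)$. By the arithmetic-geometric mean inequality, $\tr_\vp\om_w\ge6\sqrt\chi$.
\end{proof}

\section{The continuity path}\label{path}

Let $s_0=1+2\sup|S_0|$ and $\nu=1+S_0/s_0$, so that $\frac12\le\nu\le\frac32$. For $0<s\le s_0$ consider the equation
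\begin{equation}\label{eq}
S(\om_\vp)\,\om_\vp^2=s\,(\nu\,\om_0^2-\om_\vp^2),\qquad\vp\in\HH .
\end{equation}
It is solved by $\vp=0$ when $s=s_0$. An equivalent form is
\begin{equation}\label{eqF}
\Delta_\vp F=\tr_\vp\theta+s(1-\nu e^{-F}).
\end{equation}
The last term is positive wherever $F\ge\frac12$. By elliptic regularity, solutions are smooth with bounded derivatives of every order. They are the critical points of $\MM+s\JJ$, where
\[
\JJ(\vp)=\frac13\int d\vp\wedge d^c\vp\wedge(2\om_0+\om_\vp)+\frac1{s_0}\int\vp S_0\,dV .
\]

\begin{lemma}\label{open}
Near any solution, the solutions of \eqref{eq} form a smooth path $s\mapsto\vp_s\in\HH$. Suppose that along such a path $s$ stays bounded away from zero, and that the metrics $\om_{\vp_s}$ are uniformly equivalent to $\om_0$ with uniformly bounded derivatives of each order. Then $\|\partial_s\vp_s\|_\EE\le C(1+\|\vp_s\|_\EE)$.
\end{lemma}

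\begin{proof}
Let $\mathcal F$ be the space of functions in $H^7$ which define bounded functionals for the norm $\|\nabla f\|_{L^2}$. It contains $S_0$, by Hardy's inequality. By \eqref{div} and the identity $\om_\vp^2-\om_0^2=d(d^c\vp\wedge(\om_\vp+\om_0))$, the difference of the two sides of \eqref{eq}, divided by $dV$, is a smooth map from $\RR\times\HH$ to $\mathcal F$.

Let $\mathcal Df=\bar\partial\nabla^{1,0}f$, defined using $\om_\vp$. The second variations of $\MM$ and $\JJ$ along $\vp+tf$ are
\[
\int\big(|\mathcal Df|^2_\vp+S(\om_\vp)|\nabla f|^2_\vp\big)\om_\vp^2\qquad\text{and}\qquad\int|\nabla f|_\vp^2\,\om_\vp^2 .
\]
At a solution, the Hessian of $\MM+s\JJ$ is therefore
\[
\int|\mathcal Df|_\vp^2\,\om_\vp^2+s\int|\nabla f|_\vp^2\,\nu\,\om_0^2 .
\]
By Bochner's formula this is coercive for the norm $\|\nabla f\|_{H^1}$. So the linearized equation is uniquely solvable by the Lax-Milgram theorem. The linearized operator has no zeroth order term. We may thus apply interior estimates to $f$ minus its mean on each unit ball and sum. This shows that the operator is an isomorphism $\EE\to\mathcal F$, with uniformly bounded inverse under the stated hypotheses. The lemma follows from the implicit function theorem.
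\end{proof}

\begin{lemma}\label{energy}
Along the path starting from $\vp_{s_0}=0$ we have $\MM(\vp_s)\le C_0$, with $C_0$ depending only on $(X,\om_0)$.
\end{lemma}

\begin{proof}
By Hardy's inequality, $\JJ(\vp)\ge C^{-1}\|\nabla\vp\|_{L^2}^2-C\|\nabla\vp\|_{L^2}\ge-C$. Since $\vp_s$ is a critical point, the derivative of $\MM(\vp_s)+s\JJ(\vp_s)$ with respect to $s$ is $\JJ(\vp_s)$. Integrating from $s$ to $s_0$ gives the bound.
\end{proof}

\section{Control of the scale}\label{scale}

The following proposition is the core of the existence proof.

\begin{proposition}\label{boot}
Assume that $n(X)\le1$, and let $R$ be sufficiently large. Let $\vp$ solve \eqref{eq} with $0<s\le s_0$ and $\MM(\vp)\le C_0$, and suppose that
\begin{equation}\label{hyp}
\Ent(\vp)\le R^4,\qquad F\le1\ \text{ on }\{r\ge R\}.
\end{equation}
Then $\Ent(\vp)\le R^4/2$, and $F\le\frac34$ on $\{r\ge R\}$. Moreover, for all $x,y\in X$,
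\begin{equation}\label{C0}
F(x)\le C(R),\qquad|\vp(x)-\vp(y)|\le C(R)\log(2+d(x,y)).
\end{equation}
\end{proposition}

Throughout this section, implied constants are independent of $R$, $s$ and $\vp$, and $o(\cdot)$ refers to $R\to\infty$. Put
\begin{gather*}
L=\log R,\qquad\rho=\max\big(\Ent(\vp)^{1/4},R/L\big),\\
m(k)=\int_{F>k}\om_\vp^2,\qquad\Lambda=\rho^2+\int_1^\infty\sqrt{m(k)}\,dk .
\end{gather*}
Then $R/L\le\rho\le R$, and $m(k)\lesssim\rho^4/k$ for $k\ge1$. By Proposition \ref{depth} and \eqref{upper},
\begin{equation}\label{two}
-C\Lambda\le\vp(x)-c_x\le C\rho^2 .
\end{equation}
Let $w$ be the function of Lemma \ref{aux} for a cutoff $\chi$ which equals $1$ on $U\cup\{F\ge\frac12\}$ and is supported in $\{r\le2r_0\}\cup\{F\ge\frac14\}$. Then $|w|\lesssim\Lambda$.

\subsection{The maximum principle}
By \eqref{psi} and \eqref{eqF}, $\Delta_\vp(F+\psi)>0$ at points off $N$ where $F\ge\frac12$. Hence $F+\psi\le1+\max_{r\le R}\psi$ on $\{r\le R\}$. Outside $U$, the function $\psi$ is a multiple of $\log r$ up to a bounded error. So
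\begin{equation}\label{maxp}
F+\psi\le CL\ \text{ on }\{r\le R^3\},\qquad F\le C\ \text{ on }\{r\ge R/2\}.
\end{equation}
Next, for a large fixed $B$, \eqref{auxlap} shows that $\Delta_\vp(F+B(w/2-\vp))>0$ wherever $F\ge\frac12$. The maximum principle on $\{r\le R\}$, together with \eqref{upper} and \eqref{two}, gives
\begin{equation}\label{supF}
\sup F\lesssim\Lambda+\rho^2\log L .
\end{equation}

\subsection{The depth of the potential}

\begin{lemma}\label{Lambda}
For large $R$ we have $\Lambda\le\rho^2L^{4/5}$.
\end{lemma}

\begin{proof}
Suppose first that $n(X)<1$. Then $e^{-\psi}$ is locally in $L^p$ for some $p>1$, so \eqref{maxp} gives $m(k)\le R^Ce^{-(p-1)k}$ for $k\geq 1$. Use this bound for $k\ge CL$, and use $m(k)\lesssim\rho^4/k$ for smaller $k$. We get $\Lambda\lesssim\rho^2\sqrt L$, as required.

Now let $n(X)=1$, and suppose that $\Lambda>\rho^2L^{4/5}$. Then $\osc_{r\le R}\vp\lesssim\Lambda$, and $m(k)=0$ for $k\ge C\Lambda$ by \eqref{supF}. It follows that $\Lambda\lesssim\rho^2\sqrt\Lambda$, so $\Lambda\lesssim R^4$. We derive a contradiction in three steps.

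\smallskip
\emph{Step 1. We have $m(k)\lesssim\Lambda/k$ for $k\ge CL$.}

Let $B=2+\max_{r_0\le r\le R}\psi_Y\lesssim L$. Put $V=(F+\psi_Y-B)_+$ on $\{r\le R\}$. It vanishes near $\{r=R\}$, and we extend it by zero. Outside $U$ we have $F>2$ wherever $V>0$. By \eqref{psi}, \eqref{eqF} and Kato's inequality,
\[
2\,\ddc V\wedge\om_\vp\ge-C\,[E]\wedge\om_\vp-C\,1_U\,dV .
\]
The right side has bounded mass, because the areas of the $E_i$ are fixed. The left side has total mass zero. Since $\chi=1$ on $\{V>0\}$, \eqref{auxlap} gives
\[
\int V\om_\vp^2\le\int V\Delta_\vp(w/2-\vp)\,\om_\vp^2=2\int(w/2-\vp)\,\ddc V\wedge\om_\vp\lesssim\osc_{r\le R}(w/2-\vp)\lesssim\Lambda .
\]
As all $y_i<1$, there is $\epsilon_0>0$ such that $a=-\psi_Y/(1-\epsilon_0)$ has $e^a\in L^p(U)$ for some $p>1$. Outside $U$, the function $a$ is bounded above. So for large $k$ the set $\{k<F\le a\}$ has $\om_\vp^2$-measure $O(e^{-(p-1)k})$. On the rest of $\{F>k\}$ we have $V\ge\epsilon_0k-B$. The claim follows.

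\smallskip
\emph{Step 2. Let $c_U=\max_U\vp$ and $\mathfrak e=\sum_{n_i>0}\int_{E_i}(c_U-\vp)\,\om_\vp$. Then $\mathfrak e=o(\Lambda)$.}

By Proposition \ref{bmo} and the mean value inequality at unit scale,
\begin{equation}\label{L1}
\int_U(c_U-\vp)\,dV\lesssim\rho^2 .
\end{equation}
Let $\Omega=\{\vp+b_o\le c_U\}$. Since $c_U\le c_o+C\rho^2$, \eqref{sub} and \eqref{mass} show that $\Omega$ has $\om_\vp^2$-measure $O(\rho^4)$. By \eqref{upper}, \eqref{two} and $\Lambda\lesssim R^4$, it lies in $\{r\le R^3\}$.

Put $k_0=L^{3/2}$. Apply Lemma \ref{aux} with a cutoff equal to $1$ on $\Omega\cap\{F\le k_0\}$ and supported in a small neighborhood of that set. This gives $w'\le0$ with $|w'|\lesssim\rho^2\sqrt{k_0}$. Let $\sigma$ be a smooth convex function on $\RR$ with $t-1\le\sigma(t)\le t_+$ and $\sigma=0$ on $(-\infty,0]$, and set
\[
u=\sigma(w'/2+c_U-\vp-b_o).
\]
Then $u$ is supported in $\Omega$, and \eqref{auxlap} gives $\Delta_\vp u\ge-2\cdot1_{\{F>k_0\}}$. On $U$ we have
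\[
c_U-\vp-C\rho^2L^{3/4}\le u\le c_U-\vp .
\]

Choose $B'\lesssim L$ with $\xi_+\le B'$ on $\{r\le R^3\}$. By \eqref{maxp} we can then choose $B\lesssim L$ such that $F+\psi\le B$ on this set, and $\psi+1-B\le\xi_+-B'$ on its intersection with $X\setminus U$. Define
\[
G=\max(F+\psi-B,\ \xi_+-B')\le0\qquad\text{on }\{r\le R^3\}.
\]
Outside $U$, the first entry can be the larger only where $F\ge1$. Both entries have logarithmic poles along every component of $N$. Hence \eqref{psi} and \eqref{eqF} give
\[
\ddc G\wedge\om_\vp\ge C^{-1}[N]\wedge\om_\vp-C\,1_U\,dV .
\]
Pair this inequality with $u$, integrate by parts, and use \eqref{L1}. We obtain
\begin{equation}\label{ebound}
\mathfrak e\lesssim\rho^2L^{3/4}+\int_{F>k_0}(B-F-\psi)\,\om_\vp^2 .
\end{equation}

By \eqref{maxp}, $\{F>k_0\}\subset U$. Let $\delta=R^{-4}$. The inequality $t\le e^t$ gives
\[
\big(-F-(1-\delta)\psi-8L\big)e^F\le R^{-8}e^{-(1-\delta)\psi}.
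\]
Since all $n_i\le1$ and $E$ has normal crossings, $\int_Ue^{-(1-\delta)\psi}\lesssim\delta^{-2}=R^8$. By Young's inequality,
\[
\int_U|\psi|\,\om_\vp^2\lesssim\Ent(\vp)+\int_Ue^{|\psi|/2}\lesssim R^4=\delta^{-1}.
\]
So the integral in \eqref{ebound} is at most $C(1+L\,m(k_0))$, which is $O(1+\Lambda/\sqrt L)$ by Step 1. Thus $\mathfrak e=o(\Lambda)$.

\smallskip
\emph{Step 3. For fixed $\epsilon>0$ we have $m(\epsilon\Lambda)=o(1)$.}

Fix $i$ with $n_i>0$, and put $\psi_i=\log|s_i|^2$. Integration by parts on $E_i$ shows that
\[
\int_{E_i}(c_U-\vp)\,\om_0\le\int_{E_i}(c_U-\vp)\,\om_\vp\le\mathfrak e .
\]
So the Poincar\'e-Lelong formula and \eqref{L1} give
\[
\int(-\psi_i)\,\om_0\wedge(\om_0+\om_\vp)=O(1)+\int(c_U-\vp)([E_i]-\Theta_i)\wedge\om_0\lesssim\mathfrak e+\rho^2 .
\]
For $T>0$, the function $\chi_T=\max(\psi_i,-T)-\psi_i$ is supported in $U$, and it satisfies $\ddc\chi_T\ge-[E_i]-C\,1_{\{\psi_i\le-T\}}\om_0$. Since $0\le c_U-\vp\lesssim\Lambda$ on $U$,
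\[
\int\chi_T\,(\om_\vp^2-\om_0^2)=\int(\vp-c_U)\,\ddc\chi_T\wedge(\om_0+\om_\vp)\le2\mathfrak e+\frac{C\Lambda}T(\mathfrak e+\rho^2).
\]
Therefore
\[
\int_{\psi_i\le-2T}\om_\vp^2\lesssim\frac{1+\mathfrak e}T+\frac{\Lambda(\mathfrak e+\rho^2)}{T^2}.
\]
By \eqref{maxp}, the set $\{F>\epsilon\Lambda\}$ is covered by these sets with $T=\epsilon\Lambda/C$. The claim follows from Step 2.

\smallskip
Now split the integral defining $\Lambda$ at $CL$ and at $\epsilon\Lambda$. Steps 1 and 3 give
\[
\Lambda\lesssim\rho^2\sqrt L+\sqrt\epsilon\,\Lambda+\Lambda\sqrt{m(\epsilon\Lambda)} .
\]
Taking first $\epsilon$ small and then $R$ large, we contradict $\Lambda>\rho^2L^{4/5}$.
\end{proof}

\subsection{The entropy}
Write $\Lambda_*=\rho^2L^{4/5}$. By \eqref{upper}, \eqref{two} and Lemma \ref{Lambda},
\begin{equation}\label{global}
-C\Lambda_*-C\rho^2\log(2+r/\rho)\le\vp-c_o\le C\rho^2\log(2+r/\rho).
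\end{equation}
Suppose that $r(x)\ge LR$. On $\{r\le R\}$ we have $b_x\gtrsim r(x)^2$, so \eqref{global} and \eqref{upper} show that this set is disjoint from $\Omega_x$. Then $m_x(k)=0$ for $k\ge1$, and Proposition \ref{depth} gives $\vp(x)\ge c_x-C\rho^2$. Consequently, for a large fixed $B$, the function
\[
w_*=c_o-B\Big(\rho^2\log L+\rho^2\log\big(1+r^2/(LR)^2\big)+\Lambda_*\,\eta\big(r/(LR)\big)\Big)
\]
satisfies
\begin{equation}\label{barrier}
w_*+\rho^2\le\vp,\qquad|\nabla w_*|^2\lesssim\rho^2,\qquad|\nabla^2w_*|=o(1).
\end{equation}

Put $a=\sqrt R$. As a function of $r$ on $X$, define
\[
\sigma=-\Delta_{Euc}^2\log(a^2+r^2).
\]
This is a positive constant times $a^4(a^2+r^2)^{-4}$. The next lemma uses convexity to show that the average of $\vp$ at scale $a$ is much closer to $c_o$ than \eqref{global} would suggest.

\begin{lemma}\label{avg}
We have $\int_{r\le\rho}(c_o-\vp)\,\sigma\le C\rho^2\log L$.
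\end{lemma}

\begin{proof}
Let $a'=2LR$ and
\[
h=L\,\eta(r/a')\log\frac{a^2+r^2}{a'^2}.
\]
Then $|h|\lesssim L^2$ and $|\nabla^2h|\lesssim L/a^2$. By \eqref{M}, $\MM(h)\ge-CL^2$. Expanding the scalar curvature on $\{r\le a'\}$ gives
\[
S(\om_h)\,\om_h^2=\Big(S_0+L\sigma+O\big(Lr^{-2-\mu}(a+r)^{-2}+L^2(a+r)^{-6}\big)\Big)dV .
\]
The error term has $L^1$ norm $O(La^{-\mu}+L^2a^{-2})$. Hence on all of $X$ we can write
\[
S(\om_h)\,\om_h^2=L\sigma\,1_{\{r\le a'\}}\,dV+\tau_1+\tau_2 .
\]
Here $\int\log(2+r)\,|\tau_1|\lesssim1$, and $\tau_2$ is supported in $\{a'\le r\le2a'\}$ with $\int|\tau_2|\lesssim L$. The total integral of $S(\om_h)\om_h^2$ is zero, by \eqref{div} and Lemma \ref{ref}.

Let $\vp_j=\eta(r/j)\vp$. For large $j$ we have $\MM(\vp_j)\le C_0+1$. Since $\vp$ is bounded, \eqref{global} and \eqref{barrier} also hold for $\vp_j$ when $j$ is large. In particular $h+w_*\le\vp_j$. Proposition \ref{convex} gives a function $v$ with $w_*-C\rho^2\le v\le\vp_j-h$. Thus
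\[
|v-c_o|\lesssim\Lambda_*\log(2+r)\ \text{ on }X,\qquad|v-c_o|\lesssim\rho^2\log L\ \text{ on }\{a'\le r\le2a'\}.
\]
We may replace $v$ by $v-c_o$ in \eqref{subgrad}. Since $\sigma>0$, we obtain
\[
C_0+1\ge-CL^2+L\int_{r\le a'}(c_o-\vp+h)\,\sigma-C\Lambda_*-CL\rho^2\log L .
\]
Divide by $L$. The contribution of $h$ to the integral is $O(L^2)$, and that of $\{\rho\le r\le a'\}$ is $O(\Lambda_*a^4/\rho^4)$. Both are negligible.
\end{proof}

\begin{lemma}\label{ent}
For large $R$ we have $\rho=R/L$.
\end{lemma}

\begin{proof}
Let $\zeta=\eta(r/\rho)\,\Delta_{Euc}\log(a^2+r^2)$, again regarded as a function of $r$. It is nonnegative, and it is comparable to $(a+r)^{-2}$ on $\{r\le\rho\}$. On that set $\Delta_0\zeta=-\sigma+O(r^{-\mu}(a+r)^{-4})$. On $\{\rho\le r\le2\rho\}$ we have $\Delta_0\zeta=O(\rho^{-4})$. Lemma \ref{avg}, \eqref{global} and the BMO bound give
\[
\int\zeta\,\tr_0\om_\vp=2\int\zeta+\int(\vp-c_o)\,\Delta_0\zeta\lesssim\rho^2\log L .
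\]
There are $\gtrsim L$ disjoint annuli $\{t'< r<2t'\}$ with $R^{3/4}\le t'\le\rho/2$. On one of them,
\[
t'^{-2}\int_{t'\le r\le2t'}\om_\vp\wedge\om_0\lesssim\rho^2\,\frac{\log L}L .
\]
By Lemma \ref{lelong}, $\ell_\vp(o,t)$ obeys the same bound for $1\le t\le a$. For larger $t$ we use Proposition \ref{bmo}. Thus
\[
\ell_\vp(o,t)\lesssim A(t):=\rho^2\Big(\frac{\log L}L+(t/a)^{\gamma/2}\Big)\qquad\text{for all }t\ge1 .
\]
By \eqref{osc}, the mean oscillation of $\vp$ on $B(o,t)$ is also $O(A(t))$. For $B=B(o,2t)$, Caccioppoli's inequality and \eqref{global} give
\[
\int_{B(o,t)}|\nabla\vp|^2\lesssim\osc_B\vp\,\Big(\int_B|\Delta_0\vp|+t^{-2}\int_B|\vp-\vp_B|\Big)\lesssim t^2\Lambda_*\log(2+t)\,A(t).
\]
Since $\theta=O(r^{-3})$, summing over dyadic $t$ yields
\[
\int|\theta|\,|\nabla\vp|^2\lesssim\Lambda_*\rho^2\Big(\frac{\log L}L+a^{-\gamma/2}\Big)=o(\rho^4).
\]
Also $\int\vp S_0=\int(\vp-c_o)S_0=O(\Lambda_*)$. Now \eqref{M} and $\MM(\vp)\le C_0$ show that $\Ent(\vp)=o(\rho^4)$. So the maximum defining $\rho$ is attained by $R/L$.
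\end{proof}

\subsection{Proof of Proposition \ref{boot}}
By Lemmas \ref{Lambda} and \ref{ent}, $\Ent(\vp)\le R^4/L^4$ and $\Lambda\le R^2L^{-6/5}$. The bounds \eqref{C0} follow from \eqref{supF}, \eqref{upper} and \eqref{two}.

Let $r(x)\ge R$. For a small fixed $\delta$, the ball $B(x,\delta R)$ lies in $\{r\ge R/2\}$. On this ball, $F\le C$ by \eqref{maxp}, $|\theta|\lesssim R^{-3}$, and both $|w|$ and $|\vp-\vp(x)|$ are $o(R^2)$. Consider
\[
Q=F+BR^{-2}\big(w/2-\vp+\vp(x)-b_x\big).
\]
If $B$ is a large fixed constant, then $Q<0$ on the boundary of the ball. By \eqref{eqF} and \eqref{auxlap}, $\Delta_\vp Q>0$ wherever $F\ge\frac12$. So $Q\le\frac12+o(1)$ on the ball. Hence $F(x)\le\frac12+o(1)\le\frac34$. \qed

\section{Existence of scalar-flat K\"ahler metrics}\label{exist}

We now fix $R$ as in Proposition \ref{boot}, and allow constants to depend on it. The computations in the next proof are those of Chen and Cheng \cite{CC}, with a weight that localizes them.

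\begin{proposition}\label{higher}
If $\vp$ solves \eqref{eq} with $0<s\le s_0$ and satisfies \eqref{C0}, then
\[
C^{-1}\om_0\le\om_\vp\le C\om_0,\qquad|\nabla^k\om_\vp|\le C_k ,
\]
with constants independent of $s$.
\end{proposition}

\begin{proof}
Put $T=\tr_0\om_\vp$ and $T'=\tr_\vp\om_0=e^{-F}T$. Fix $x\in X$, and let $\vp'=\vp-\vp(x)+b_x$. By \eqref{C0}, $\vp'\ge C^{-1}d(x,\cdot)^2-C$. For a large fixed $\lambda$, \eqref{eqF} shows that $H=F+\lambda\vp'$ satisfies
\[
\Delta_\vp H\le C-T'.
\]
At the minimum of $H$ we get $2e^{-F/2}\le T'\le C$. So $H\ge-C$ everywhere, and $F(x)\ge-C$. Thus $F$ is bounded, and $T$ and $T'$ are comparable and bounded below.

Next we bound $T$ locally in $L^p$. The Aubin-Yau inequality gives $\Delta_\vp\log T\ge\Delta_0F/T-CT'$. Let $W=e^{-\alpha H}T$ with $\alpha$ large. Integrating $\Delta_\vp W^p$, which is justified by the Gaussian decay of $W$, we get
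\begin{equation}\label{Lp}
\int W^p\Big(p\,|\nabla\log W|_\vp^2+\frac\alpha2T'-C\alpha+\frac{\Delta_0F}T\Big)\om_\vp^2\le0 .
\end{equation}
Put $V=\alpha H-F$. Then $\Delta_0F\ge(\alpha-1)^{-1}\Delta_0V-2\lambda T$, and $W^pe^F/T=W^{p-1}e^{-V}$. Using $|\nabla f|_0^2\le T|\nabla f|_\vp^2$, we find
\begin{align*}
\int W^{p-1}e^{-V}\Delta_0V&=\int W^{p-1}e^{-V}\big(|\nabla V|_0^2-(p-1)\langle\nabla\log W,\nabla V\rangle_0\big)\\
&\ge-\frac{p^2}4\int W^p\,|\nabla\log W|_\vp^2\,\om_\vp^2 .
\end{align*}
If $\alpha-1\ge p/4$, this is absorbed by the first term in \eqref{Lp}. We obtain $\int W^p(T'-C)\,\om_\vp^2\le0$, and hence $\int W^p\le C_p\int e^{-\alpha pH}\le C_p'$. So $\|T\|_{L^p(B(x,1))}$ is bounded uniformly in $x$, for each $p$.

Now work in a holomorphic chart of fixed size around $x$, rescaled to the unit ball $B_1$. Let $g_{i\bar j}$ be the coefficients of $\om_\vp$, and put $\tilde F=\log\det g_{i\bar j}$ and $\tilde T=\sum g_{i\bar i}$. Then $\Ric(\om_\vp)=-\ddc\tilde F$. Also $\Delta_\vp\tilde F=s(1-\tilde\nu e^{-\tilde F})$, where $\tilde\nu$ is a fixed smooth function. With all norms taken in $\om_\vp$, Bochner's formula gives
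\begin{multline*}
e^{-\tilde F/2}\Delta_\vp\big(e^{\tilde F/2}|\nabla\tilde F|^2\big)=\big|\tilde F_{;ij}+\tfrac12\tilde F_i\tilde F_j\big|^2+|\tilde F_{i\bar j}|^2\\
+\tfrac12|\nabla\tilde F|^2\Delta_\vp\tilde F+2\langle\nabla\Delta_\vp\tilde F,\nabla\tilde F\rangle .
\end{multline*}
Concavity of $\log\det$ gives $\Delta_\vp\tilde T\ge\sum\tilde F_{i\bar i}\ge-\tilde T\,|\tilde F_{i\bar j}|$. Hence $u=e^{\tilde F/2}|\nabla\tilde F|^2+\tilde T$ satisfies
\[
\Delta_\vp u\ge-C\tilde Tu .
\]
The eigenvalues of $g_{i\bar j}$ lie between $1/(C\tilde T)$ and $\tilde T$. Test the last inequality with $\chi^2u^{q-1}$, where $q\ge2$ and $\chi$ is a cutoff. Then use H\"older's inequality, the $L^6$ bound for $\tilde T$, and the embedding $W^{1,12/7}\subset L^3$. The result is
\[
\|\chi u^{q/2}\|_{L^3}\le Cq\,\|\chi\|_{C^1}\|u^{q/2}\|_{L^{5/2}(\operatorname{supp}\chi)} .
\]
Moser iteration and the usual interpolation give $\sup_{B_{1/2}}u\le C\|u\|_{L^1(B_{3/4})}$. The right side is bounded, by Caccioppoli's inequality for the bounded function $\tilde F$.

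So $\om_\vp$ is uniformly equivalent to $\om_0$, and $F$ is uniformly Lipschitz. For the complex Monge-Amp\`ere equation with positive H\"older right side, a Laplacian bound implies an interior $C^{2,\alpha}$ bound \cite{Wa}. Schauder estimates for this equation and for \eqref{eqF} then bound all higher derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Let $(s_*,s_0]$, with $s_*\geq0$, be the maximal interval on which the path $\vp_s$ from $\vp_{s_0}=0$ exists. The conditions \eqref{hyp} hold at $s_0$, and they are closed along the path. By Lemma \ref{energy} and Proposition \ref{boot} they are also open. So they hold on the whole interval, and Proposition \ref{higher} applies. If $s_*>0$, then by Lemma \ref{open} the path converges in $\HH$ as $s\to s_*$ and continues past $s_*$. Hence $s_*=0$.

As $s\to0$, a subsequence of $\vp_s-\vp_s(o)$ converges in $C^\infty_{loc}$ to a function $\vp$. The metric $\om_\vp$ is scalar-flat and satisfies the bounds of Proposition \ref{higher}, and $\vp=O(\log(2+r))$. It remains to check the decay.

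By \eqref{qg} and uniform equivalence, the forms $\ddc\vp_s$ are bounded in $L^2$. So $\ddc\vp$ lies in $L^2$, and it tends to zero at infinity because its derivative is bounded. It follows that $\Delta_\vp r^{-\mu}\le-C^{-1}r^{-2-\mu}$ for large $r$. Since $\Delta_\vp F=\tr_\vp\theta=O(r^{-2-\mu})$ and $F\to0$, the maximum principle gives $F=O(r^{-\mu})$.

Rescale the balls $B(x,\delta_0r(x))$ to unit size. The De Giorgi-Nash estimate gives a uniform H\"older bound for $F$. Then \cite{Wa} and Schauder theory bound all derivatives of the rescaled metrics. Finally, apply linear Schauder estimates to
\[
\Delta_\vp F=\tr_\vp\theta,\qquad\ddc\vp\wedge(\om_0+\om_\vp)=(e^F-1)\,\om_0^2 .
\]
They give $F\in C^\infty_{-\mu}$ and then $\vp\in C^\infty_{2-\mu}$. Together with Lemma \ref{ref}, this proves the theorem.
\end{proof}

\section{Classes without scalar-flat metrics}\label{non}

\begin{proposition}\label{obstr}
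Suppose that $\kappa$ contains a scalar-flat K\"ahler ALE metric. Let $Z=\sum z_iE_i$ be an effective integral divisor, and let $D$ be its reduced support. If $\lambda>0$ and $\kappa-\lambda Z\in\KK(X)$, then
\begin{equation}\label{slope}
\lambda\,(K_X+D)\cdot Z\le2\,\kappa\cdot D .
\end{equation}
\end{proposition}

\begin{proof}
Take the scalar-flat metric as $\om_0$. By Proposition \ref{convex} with $h=0$, the K-energy is nonnegative on smooth compactly supported potentials.

By Lemma \ref{pos}(iii), there is $f\in C_c^\infty$ such that $\psi_Z=\sum z_i\log|s_i|^2+f$ satisfies $\ddc\psi_Z=[Z]-\Theta$ with $\om_0-\lambda\Theta>0$. For $T>0$, define
\[
\vp_T=\lambda\log\frac{e^{\psi_Z}+e^{-T}}{1+e^{-T}},\qquad\sigma=\frac{e^{\psi_Z}}{e^{\psi_Z}+e^{-T}} .
\]
The functions $\vp_T$ are smooth and supported in a fixed compact set, and $|\vp_T|\le\lambda|\psi_Z|$. The form
\[
\om_T:=\om_{\vp_T}=\om_0-\lambda\sigma\Theta+\lambda\sigma(1-\sigma)\,d\psi_Z\wedge d^c\psi_Z
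\]
is positive. In this proof, constants may depend on $\lambda$ and $Z$ but not on $T$.

Write $\psi_D=\sum_{z_i>0}\log|s_i|^2$ and $\ddc\psi_D=[D]-\Theta_D$. Then $e^F\le C(1+|\nabla\psi_Z|^2)\le Ce^{-\psi_D}$. On $D$, the function $\vp_T$ is a constant equal to $-\lambda T+O(1)$. Hence
\[
\Ent(\vp_T)\le C-\int\psi_D\,(\om_T^2-\om_0^2)\le C+2\lambda T\,\kappa\cdot D+\int\vp_T\,\Theta_D\wedge(\om_0+\om_T).
\]
The last two terms of \eqref{M} add up to $-\int\vp_T\,\theta\wedge(\om_0+\om_T)$. Put $\beta=\theta-\Theta_D$, which represents $-(K_X+D)$. Since $\vp_T$ is bounded in $L^1$, integration by parts gives
\[
\MM(\vp_T)\le C+2\lambda T\,\kappa\cdot D+\lambda^2\int\sigma^2\,d\psi_Z\wedge d^c\psi_Z\wedge\beta .
\]
Regard $\sigma$ as a function of $t=\psi_Z$. Let $G(t)$ solve $G''=\sigma^2$, with $G$ and $G'$ vanishing at $-\infty$. Then $G(\psi_Z)$ is smooth on $X$ and constant near infinity. We have
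\[
\ddc G(\psi_Z)=\sigma^2d\psi_Z\wedge d^c\psi_Z-G'(\psi_Z)\,\Theta,\qquad G'(\psi_Z)=T+O(1+|\psi_Z|).
\]
By Stokes' theorem, the last integral above equals $T\int\Theta\wedge\beta+O(1)$. Therefore
\[
0\le\MM(\vp_T)\le\lambda T\big(2\,\kappa\cdot D-\lambda(K_X+D)\cdot Z\big)+C .
\]
Letting $T\to\infty$ proves \eqref{slope}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b)]
Let $D$ be the reduced support of $N$, and choose $j$ with $n_j>1$. For a small rational $\epsilon>0$, let $Z$ be the $\QQ$-divisor supported on $D$ with $Z\cdot E_j=-1$ and $Z\cdot E_i=-\epsilon$ for the other components of $D$. By negative definiteness, all its coefficients on $D$ are positive. Since $(K_X+N)\cdot Z=0$,
\[
(K_X+D)\cdot Z=\sum_{E_i\subset D}(n_i-1)(-Z\cdot E_i)>0 .
\]
Multiply $Z$ by a positive integer to make it integral. Consider the classes $\kappa$ satisfying
\[
\kappa\cdot E_i>\max(0,Z\cdot E_i)\ \text{ for all }i,\qquad2\,\kappa\cdot D<(K_X+D)\cdot Z .
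\]
These form an open subset of $\KK(X)$. It is nonempty, because the areas $\kappa\cdot E_i$ can be prescribed freely and $Z\cdot E_i<0$ for $E_i\subset D$. Every such class violates \eqref{slope} with $\lambda=1$.
\end{proof}

\section{Minimal surfaces and blow-ups}\label{app}

\begin{proof}[Proof of Theorem \ref{minimal}]
If $X$ is minimal, then $K_X\cdot E_i\ge0$ for all $i$, so $N_Y$ is effective. Thus $N=N_Y$, and $n(X)<1$. Blowing up distinct points off $E$ adds disjoint $(-1)$-curves and does not change $N$. Each class in $\KK(X)$ contains a K\"ahler metric which is ALE in the given coordinates, so existence follows from Theorem \ref{main}(a). By \cite[Theorem C]{Yao}, two cohomologous scalar-flat K\"ahler forms which are ALE of order greater than $1$ in the same coordinates are equal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{example}]
The surface $X_k$ carries ALE K\"ahler metrics, by Lemma \ref{pos}(iii) applied to the pull-back of the Euclidean form minus $\sum a_i\Theta_i$. We have $E_0^2=-k-1$, and $E_j^2=-2$ and $E_j'^2=-1$ for $j\ge1$. One checks that
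\[
N=\frac{2(k-1)}{k+2}\Big(E_0+\frac12\sum_{j\geq1}E_j\Big).
\]
So $n(X_k)\le1$ exactly when $k\le4$, with equality for $k=4$.

For $k=5$, take $Z=2E_0+E_1+\dots+E_5$. Then $Z\cdot E_0=-7$, $Z\cdot E_j=0$, $Z\cdot E_j'=1$ and $(K_X+D)\cdot Z=1$. Hence $\kappa-\lambda Z\in\KK(X_5)$ whenever $0<\lambda<\min_j\kappa\cdot E_j'$. If $\kappa$ contains a scalar-flat K\"ahler ALE metric, then \eqref{slope} gives $\min_j\kappa\cdot E_j'\le2\,\kappa\cdot D$.
\end{proof}

\end{document}
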